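\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}{Fact}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dens}{\operatorname{dens}}

\title[Banach spaces without non-trivial Lipschitz retracts]{Large Banach spaces without non-trivial Lipschitz retracts among their subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every infinite cardinal $\lambda$ we construct a Banach space of density $\lambda$ in which no infinite-dimensional subspace of smaller density is a Lipschitz retract. When $\lambda$ lies below the first $\omega$-Erd\H{o}s cardinal, the only subspaces that are Lipschitz retracts are those of finite dimension or finite codimension. This is a nonlinear counterpart of the large indecomposable spaces of Koszmider, Shelah and \'Swi\k{e}tek, and a Banach space counterpart of a metric example of H\'ajek and Quilis.
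\end{abstract}

\maketitle

\section{Introduction}

A closed subspace $Y$ of a real Banach space $X$ is a \emph{Lipschitz retract} of $X$ if some Lipschitz map $R\colon X\to Y$ fixes every point of $Y$. Bounded linear projections are such maps, so subspaces of finite dimension or finite codimension always qualify. We call $X$ \emph{Lipschitz indecomposable} if no other closed subspace does. This asks for much more than indecomposability. For instance, $c_0$ is a Lipschitz retract of every space that contains it \cite{Lin64}.

We prove the following theorem in ZFC.

\begin{thmx}\label{main}
For every infinite cardinal $\lambda$ there is a Banach space $X$ of density $\lambda$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item No infinite-dimensional closed subspace of density less than $\lambda$ is a Lipschitz retract of $X$.
\item If $\lambda$ is below the first $\omega$-Erd\H{o}s cardinal, then $X$ is Lipschitz indecomposable: a closed subspace is a Lipschitz retract of $X$ if and only if it has finite dimension or finite codimension.
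\end{enumerate}
\end{thmx}

The hypothesis in (ii) means that $\lambda\not\to(\omega)^{<\omega}_2$. In other words, there are sets $Q_r\subset[\lambda]^r$, $r\geq1$, such that no infinite subset of $\lambda$ is homogeneous for all of them. The first cardinal for which this fails, if there is one, is strongly inaccessible (see \cite{Kan03}). So (ii) covers $\aleph_1$, the continuum, $\beth_\omega$ and every other cardinal below the first inaccessible, and it is consistent with ZFC that it covers all infinite cardinals.

We first recall the linear background. Gowers and Maurey \cite{GM93} built the first indecomposable Banach space. It is separable and reflexive, and a reflexive subspace that is a Lipschitz retract is complemented \cite{Lin64}. So their space already gives the case $\lambda=\aleph_0$ of Theorem \ref{main}. This route is closed for larger spaces: non-separable reflexive spaces are decomposable, and so are dual spaces of density greater than the continuum \cite{HM82}. Koszmider \cite{Kos04} found indecomposable spaces of the form $C(K)$. Koszmider, Shelah and \'Swi\k{e}tek \cite{KSS18} obtained arbitrarily large ones under the Generalized Continuum Hypothesis, and hence spaces without infinite-dimensional complemented subspaces below any given density. These $C(K)$ spaces contain $c_0$, so they have infinite-dimensional separable Lipschitz retracts. We know of no earlier non-separable Lipschitz indecomposable space.

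On the nonlinear side, H\'ajek and Quilis \cite{HQ22b} constructed a complete metric space in which singletons are the only separable Lipschitz retracts. Their motivation was a question about Banach spaces, discussed also in \cite{HQ22a} and \cite{GMQ23}. Complemented subspaces are Lipschitz retracts, and subspaces that are Lipschitz retracts are locally complemented. The first class can be trivial. The second is always rich, since every subspace lies in a locally complemented one of the same density \cite{HM82}. Which of the two do Lipschitz retracts resemble? Theorem \ref{main} shows that they can be exactly as scarce as complemented subspaces, in spaces of very large density. By the composition argument in \cite[Section 1]{HQ22b}, the locally complemented subspaces excluded by the theorem are not Lipschitz retracts of their own biduals either.

The space in \cite{HQ22b}, called a \emph{skein}, is obtained by repeatedly attaching \emph{threads} to pairs of points. We keep this plan and these two words, but we attach linear threads to finite tuples of vectors. The other ingredients also have precedents. The basic step glues a finite-dimensional $L_1$-space along a Hilbertian subspace, as in Pisier's construction \cite{Pis83}, with small weights as in \cite{BP83}. Following a trace through a sequence of larger and larger blocks is the method of Enflo \cite{Enf73} and Davie \cite{Dav73}. Recording the history of a block in its size is the coding of Maurey and Rosenthal \cite{MR77}. The averaging of Lipschitz maps comes from \cite{Lin64} and \cite{GK03}. The use of the first $\omega$-Erd\H{o}s cardinal follows Silver \cite{Sil70} and Shelah \cite{She82}; it plays a similar role for modules in \cite{GS07}.

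The article is organized as follows. Section 2 provides the sets of signs from which everything is built. Section 3 uses them to define \emph{links}, and studies Hilbert-valued operators on spaces assembled from links. In Section 4 we arrange links into coloured trees, which are our threads, and we prove Theorem \ref{main}. Roughly, a Lipschitz retraction produces linear maps that can be extended one finite step at a time. These maps must send a suitable thread into a different thread with the same colours, and the colours are chosen to make this impossible. Apart from elementary facts, the only result we use without proof is Dvoretzky's theorem.

\section{Construction of the fundamental pieces: Sparse sets of signs}

For a finite set $I$, we write $\|\cdot\|_r$ for the usual $\ell_r$-norm on $\R^I$. Absolute values, powers and inequalities between vectors are understood coordinatewise. For every integer $k\geq6$ put
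$$N_k=2^{2^{k^2}},\qquad \eta_k=2^{-2^k}.$$
These numbers satisfy
\begin{equation}\label{numbers}
6\eta_k\leq\tfrac1{10},\qquad \eta_{k+1}=\eta_k^2,\qquad N_k^{-1/6}\leq\eta_k^2,\qquad N_{k+1}=N_k^{2^{2k+1}}.
\end{equation}

\subsection{Sets of signs}

\begin{lemma}\label{signs}
Let $k\geq6$ and $N=N_k$. There is a set $\Omega_k\subset\{-1,1\}^N$ with exactly $N_{3k+3}$ elements such that, writing $\E$ for the average over $\omega\in\Omega_k$:
\begin{enumerate}[label=(\arabic*)]
\item $|\langle\omega,\omega'\rangle|\leq N^{2/3}$ for distinct $\omega,\omega'\in\Omega_k$;
\item $\E\langle b,\omega\rangle^2\geq\frac12\|b\|_2^2$ and $\E\langle b,\omega\rangle^4\leq4\|b\|_2^4$ for all $b\in\R^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $M=N_{3k+3}$, so that $N^9\leq M\leq2^{N^{1/4}}$. Draw $M$ independent uniformly distributed sign vectors. By Hoeffding's inequality, (1) fails with probability at most $2M^2e^{-N^{1/3}/2}<1/2$. By Chebyshev's inequality, the probability that $|\E\prod_{j\in J}\omega_j|>N^{-2}$ for some non-empty $J$ with $|J|\leq4$ is at most $N^8/M<1/2$. Fix a sample that avoids both events.

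For $p=2,4$, the moment $\E\langle b,\omega\rangle^p$ differs from the corresponding moment on the full cube by at most $N^{-2}\|b\|_1^p\leq N^{p/2-2}\|b\|_2^p$. On the full cube the second moment is $\|b\|_2^2$ and the fourth is at most $3\|b\|_2^4$. This gives (2).
\end{proof}

The sets $\Omega_k$ are fixed from now on, each with a linear order.

\begin{lemma}\label{lifting}
Let $k\geq6$ and $N=N_k$.
\begin{enumerate}[label=(\arabic*)]
\item For every $b\in\R^N$ there is $y_b\colon\Omega_k\to\R$ such that $\E\,\omega_jy_b(\omega)=b_j$ for all $j\leq N$ and $\max|y_b|\leq6\|b\|_2$.
\item Every $y\colon\Omega_k\to\R$ satisfies $\big(\sum_j(\E\,\omega_jy(\omega))^2\big)^{1/2}\leq2\big(\E|y|^{4/3}\big)^{3/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in\R^N$, H\"older's inequality and Lemma \ref{signs}(2) give
$$\E|\langle x,\omega\rangle|\geq\big(\E\langle x,\omega\rangle^2\big)^{3/2}\big(\E\langle x,\omega\rangle^4\big)^{-1/2}\geq\tfrac16\|x\|_2 .$$
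So $\langle x,\cdot\rangle\mapsto\langle x,b\rangle$ is a functional of norm at most $6\|b\|_2$ on a subspace of $L_1(\Omega_k)$. Any Hahn--Banach extension of it can serve as $y_b$. Statement (2) is dual to the bound on the fourth moment.
\end{proof}

We fix one choice of $y_b$ for every $k$ and $b$.

\subsection{Sparse approximations}

Define a linear map $\Theta_k\colon\R^{N_k}\to\R^{\Omega_k}$ by $(\Theta_kx)_\omega=N_k^{-1/2}\langle x,\omega\rangle$. By H\"older's inequality,
\begin{equation}\label{theta}
\|\Theta_kx\|_\infty\leq\|x\|_2\qquad\text{and}\qquad\|\Theta_kx\|_\infty\leq N_k^{-1/4}\|x\|_{4/3}.
\end{equation}
The vectors of $\Omega_k$ are almost orthogonal, so $\Theta_kx$ has only a few large coordinates.

\begin{lemma}\label{sparse}
There is a (nonlinear) map $\theta_k\colon\R^{N_k}\to\R^{\Omega_k}$ such that, for all $x$,
$$\|\theta_kx\|_2\leq2\|x\|_2,\qquad\|\theta_kx\|_{4/3}\leq N_k\|x\|_2,\qquad\|\Theta_kx-\theta_kx\|_\infty\leq2N_k^{-1/6}\|x\|_2.$$
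\end{lemma}

\begin{proof}
Put $N=N_k$ and $s=\lfloor N^{1/3}\rfloor$. Let $\theta_kx$ keep $s$ coordinates of $\Theta_kx$ of largest modulus, and replace the others by $0$. By Lemma \ref{signs}(1), the Gram matrix of any $s$ of the unit vectors $N^{-1/2}\omega$ has norm at most $1+sN^{-1/3}\leq2$. Hence $\|\theta_kx\|_2^2\leq2\|x\|_2^2$. It follows that $\|\theta_kx\|_{4/3}\leq s^{1/4}\sqrt2\,\|x\|_2$, and that each discarded coordinate has modulus at most $\sqrt{2/s}\,\|x\|_2$.
\end{proof}

\section{Construction of the building blocks: Linked spaces}

\begin{definition}
A \emph{linked system} consists of a set $\Gamma$ of \emph{generators}, identified with the unit vectors of $\ell_1(\Gamma)$, and a well-ordered set of \emph{links}. Each link $a$ has
\begin{itemize}
\item a \emph{level} $k=k(a)\geq6$;
\item a set $\Gamma_a=\{e_{a,\omega}\colon\omega\in\Omega_k\}$ of distinct generators;
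\item a \emph{port} $u_a=(u_{a,j})_{j\leq N_k}$, which is a tuple of finitely supported vectors in the unit ball of $\ell_1(\Gamma)$.
\end{itemize}
The sets $\Gamma_a$ are pairwise disjoint, and the generators outside their union are called \emph{free}. The port of $a$ must be supported on free generators and generators of links that precede $a$. The associated \emph{linked space} $X$ is the quotient of $\ell_1(\Gamma)$ by the smallest closed subspace that forces the relations
\begin{equation}\label{relation}
\E\,\omega_je_{a,\omega}=\frac{\eta_k}{\sqrt{N_k}}\,u_{a,j}\qquad(a\text{ a link},\ k=k(a),\ j\leq N_k).
\end{equation}
\end{definition}

We use the same symbol for a vector of $\ell_1(\Gamma)$ and for its class in $X$. A set $F\subset\Gamma$ is \emph{closed} if, whenever it meets some $\Gamma_a$, it contains $\Gamma_a$ and the support of $u_a$. By induction along the links, the smallest closed set containing a given finite set is finite.

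A bounded function $\phi\colon\Gamma\to\R^I$, with $I$ finite, extends linearly to $\ell_1(\Gamma)$, and we put $\|\phi\|_r=\sup_{\gamma\in\Gamma}\|\phi(\gamma)\|_r$. We call $\phi$ a \emph{test} if it respects the relations \eqref{relation}. Thus tests are exactly the operators $X\to\R^I$, and $\|\phi\|_r$ is the operator norm into $\ell_r(I)$. For a test $v=(v_j)_{j\leq N}$ and a tuple $y=(y_j)_{j\leq N}$ in $X$, define the \emph{trace}
$$\tau(v,y)=\frac1N\sum_{j\leq N}v_j(y_j).$$
A link allows us to move a trace from its port to its generators.

\begin{lemma}\label{trace}
Let $a$ be a link of level $k$, let $v\colon X\to\R^{N_k}$ be a test, and put $f=\eta_k^{-1}\Theta_kv$. If $T$ is a linear map into $X$ defined on a subspace of $X$ containing $\Gamma_a$, then
$$\tau(v,Tu_a)=\E\,f_\omega(Te_{a,\omega}).$$
\end{lemma}

\begin{proof}
Apply $v_jT$ to \eqref{relation} and sum over $j$.
\end{proof}

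Next we turn an arbitrary bounded function $\phi\colon\Gamma\to\R$ into a test $g$, called its \emph{completion}. Put $g=\phi$ on the free generators. If $a$ has level $k$ and $g$ is defined on all earlier links, put
\begin{equation}\label{completion}
g(e_{a,\omega})=\phi(e_{a,\omega})+y_b(\omega),\quad\text{where}\quad b_j=\frac{\eta_k}{\sqrt{N_k}}\,g(u_{a,j})-\E\,\omega_j\phi(e_{a,\omega}).
\end{equation}
A function with values in $\R^I$ is completed one coordinate at a time. For such a function, define two vectors of $\R^I$ by
$$p_a(\phi)=\big(\E|\phi(e_{a,\omega})|^{4/3}\big)^{3/4},\qquad q_a(\phi)=\Big(\frac1{N_k}\sum_{j}\phi(u_{a,j})^2\Big)^{1/2}.$$
Directly from these formulas,
\begin{equation}\label{means}
\|p_a(\phi)\|_r\leq\|\phi\|_r\ \ (r=\tfrac43,2),\qquad\|q_a(\phi)\|_2\leq\max_j\|\phi(u_{a,j})\|_2.
\end{equation}

\begin{lemma}\label{complete}
Let $g$ be the completion of a bounded function $\phi\colon\Gamma\to\R^I$.
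\begin{enumerate}[label=(\arabic*)]
\item If $\gamma\in\Gamma_a$, then $|g(\gamma)-\phi(\gamma)|\leq12\,p_a(\phi)+6\eta_{k(a)}\,q_a(g)$.
\item $g$ is a test, and $\|g\|_2\leq15\|\phi\|_2$.
\item Let $f$ be a test and $F$ a closed set. If $\|\phi(\gamma)-f(\gamma)\|_\infty\leq\varepsilon$ for all $\gamma\in F$, then $\|g(\gamma)-f(\gamma)\|_\infty\leq15\varepsilon$ for all $\gamma\in F$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each coordinate, Lemma \ref{lifting}(2) gives $\|b\|_2\leq2p_a(\phi)+\eta_kq_a(g)$ for the vector $b$ in \eqref{completion}. So (1) follows from Lemma \ref{lifting}(1).

The relations hold by the choice of $b$. The bound in (2) follows from (1) and \eqref{means} by induction along the links, because $1+12+\frac{15}{10}\leq15$.

For (3), note that $b$ does not change if $\phi$ and $g$ are replaced by $\phi-f$ and $g-f$. Hence (1) also holds with $p_a(\phi-f)$ and $q_a(g-f)$ on the right-hand side. Now run the same induction over the links contained in $F$.
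\end{proof}

The following proposition is the main estimate. Suppose that we complete a sparse function with values in $\R^{N_\ell}$. Then $\Theta_\ell$ sees only what has entered through the ports of links of level exactly $\ell$. Lower links are too small to destroy sparsity, and higher links have negligible weight.

\begin{proposition}\label{estimate}
Let $\ell\geq7$, and let $\phi\colon\Gamma\to\R^{N_\ell}$ satisfy $\|\phi\|_2\leq A$ and $\|\phi\|_{4/3}\leq N_{\ell-1}A$. Let $g$ be its completion. For each link $a$ of level $\ell$ put $P_a=\max_j\|g(u_{a,j})\|_2$, and let $P\geq0$ be an upper bound for these numbers. Then there is a function $z\colon\Gamma\to\R^{N_\ell}$ such that
$$\|\eta_\ell^{-1}\Theta_\ell g-\Theta_\ell z\|_\infty\leq200\,\eta_\ell A,\qquad\|z\|_2\leq6P,$$
and $\|z(\gamma)\|_2\leq6P_a$ whenever $a$ has level $\ell$ and $\gamma\in\Gamma_a$.
\end{proposition}

\begin{proof}
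Put $D=N_{\ell-1}$. We use the following elementary fact: if $|w|\leq m_1+m_2$ with $m_1,m_2\geq0$, then $w=w_1+w_2$ with $|w_i|\leq m_i$. For $\gamma\in\Gamma_a$, Lemma \ref{complete}(1) and \eqref{means} give
\begin{equation}\label{split}
|g(\gamma)|\leq m+6\eta_{k(a)}q_a(g),\qquad\text{where }m\geq0\text{ and }\|m\|_{4/3}\leq13AD.
\end{equation}
For $n\geq0$, let $W_n$ be the absolutely convex set of all vectors $x+y$ with
$$\|x\|_{4/3}\leq13AD^{n+1},\qquad\|y\|_2\leq6\eta_\ell P+90A(2^{-n}+\eta_\ell^2).$$
We show by induction on $n$ that $g(\Gamma)\subset W_n$. For $n=0$ this follows from $\|g\|_2\leq15A$. Assume it for $n$, and let $\gamma\in\Gamma$. If $\gamma$ is free, then $g(\gamma)=\phi(\gamma)\in W_{n+1}$. Otherwise $\gamma\in\Gamma_a$ for a link $a$ of some level $k$, and we estimate the last term in \eqref{split}.

If $k=\ell$, its $2$-norm is at most $6\eta_\ell P_a$. If $k>\ell$, its $2$-norm is at most $6\eta_\ell^2\cdot15A$. If $k<\ell$, write $g(u_{a,j})=x_j+y_j$ according to the definition of $W_n$. Then
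$$q_a(g)\leq\frac1{\sqrt{N_k}}\sum_j|x_j|+\Big(\frac1{N_k}\sum_jy_j^2\Big)^{1/2}.$$
The first summand has $\frac43$-norm at most $\sqrt D\max_j\|x_j\|_{4/3}$, and the second has $2$-norm at most $\max_j\|y_j\|_2$. Since $6\eta_k\leq1/10$, we get $g(\gamma)\in W_{n+1}$ in all three cases.

Now take $n=2^{\ell+1}$, so that $2^{-n}=\eta_\ell^2$. For every $\gamma$ we can write $g(\gamma)=x+x'+\eta_\ell z(\gamma)$ with
$$\|x\|_{4/3}\leq13AD^{n+1},\qquad\|x'\|_2\leq180A\eta_\ell^2,\qquad\|z(\gamma)\|_2\leq6P.$$
If $\gamma\in\Gamma_a$ and $a$ has level $\ell$, we take this decomposition directly from \eqref{split}, with $x'=0$ and $\|z(\gamma)\|_2\leq6P_a$. By \eqref{numbers} we have $N_\ell^{1/4}=D^{2^{2\ell-3}}\geq D^{4n}$. So \eqref{theta} gives
$$\|\Theta_\ell x\|_\infty\leq13AD^{1-3n}\leq A\eta_\ell^2\qquad\text{and}\qquad\|\Theta_\ell x'\|_\infty\leq180A\eta_\ell^2.$$
Dividing by $\eta_\ell$ finishes the proof.
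\end{proof}

\section{Construction of the skein Banach spaces}

\subsection{Threads and skeins}

Fix an infinite cardinal $\lambda$. If $\lambda$ is below the first $\omega$-Erd\H{o}s cardinal, choose sets $Q_r\subset[\lambda]^r$, $r\geq1$, that have no common infinite homogeneous set. Otherwise let all the $Q_r$ be empty. View $Q_r$ as an $r$-ary relation, and consider the structure $\mathfrak M=(\lambda,<,Q_1,Q_2,\dots)$.

List the first-order formulas of $\mathfrak M$ as $(\varphi_n)_{n\geq1}$, with repetitions if needed, so that the free variables of $\varphi_n$ are among $x_0,\dots,x_n$. Define the \emph{colour} of a sequence in $\lambda$ of length at least two by
$$c(\alpha_0,\dots,\alpha_n)=\begin{cases}1,&\text{if }\mathfrak M\models\varphi_n(\alpha_0,\dots,\alpha_n),\\2,&\text{otherwise.}\end{cases}$$

\begin{definition}
Let $k\geq6$ be a multiple of $3$, let $u$ be a port of length $N_k$, and let $\alpha<\lambda$. The \emph{thread attached to $u$ with name $\alpha$} is the following tree of new links, each of which carries a \emph{label} in $\lambda^{<\omega}$.
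\begin{itemize}
\item The \emph{root} has level $k$, port $u$ and label $(\alpha)$.
\item Let $a$ be a link of the thread, with level $k'$ and label $s$. For $\xi<\lambda$ put $\ell=3k'+c(s^\frown\xi)$. For each such $\xi$ and each $I\subset\Omega_{k'}$ with $|I|=N_\ell$, the link $a$ has a \emph{child} with level $\ell$, port $(e_{a,\omega})_{\omega\in I}$ and label $s^\frown\xi$.
\end{itemize}
\end{definition}

The roots are precisely the links whose level is a multiple of $3$. The level of any other link determines both the level of its parent and the colour of its label.

Split $\lambda$ into sets $\Lambda_1,\Lambda_2,\dots$ of cardinality $\lambda$, and start with $\lambda$ free generators. At stage $n\geq1$, consider all ports with rational coordinates that are supported on the generators built so far and have length $N_k$ for a multiple $k\geq6$ of $3$. There are $\lambda$ such ports. Split $\Lambda_n$ into sets of cardinality $\lambda$, one for each port, and attach to each port one thread for every name in its set.

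Well-order the links first by stage, then by depth in their thread, and then arbitrarily. We obtain a linked system, and we call its linked space $X$ the \emph{$\lambda$-skein}. Different threads have different names. Every rational port of one of the above lengths carries $\lambda$ threads.

Since $|\Gamma|=\lambda$, we have $\dens X\leq\lambda$. By Lemma \ref{complete}(2), applied to the indicator function of a free generator, distinct free generators are at distance at least $1/15$. Hence $\dens X=\lambda$.

For the rest of this section, let $K\geq1$ and let $R\colon X\to Y$ be a $K$-Lipschitz retraction onto a closed subspace $Y$ of infinite dimension and infinite codimension.

\subsection{First reduction: from the retraction to linear maps}

Let $E\subset X$ be a finite-dimensional subspace, and let $\rho$ be a compactly supported $C^1$ probability density on $E$. Define $T_\rho\colon E\to Y$ by
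$$T_\rho x=-\int_E\partial_x\rho(\xi)\,R(\xi)\,d\xi=\lim_{t\to0}\int_E\rho(\xi)\,\frac{R(\xi+tx)-R(\xi)}t\,d\xi.$$
We call the maps $T_\rho$ the \emph{averages} of $R$.

\begin{lemma}\label{averages}
\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item Every average is linear and has norm at most $K$. An average defined on a subspace of $Y$ is the identity on that subspace.
\item Let $T$ be an average on $E$, let $E'\supset E$ be finite-dimensional, and let $\varepsilon>0$. Then there is an average $T'$ on $E'$ with $\|T'|_E-T\|\leq\varepsilon$.
\item Every operator $V\colon Y\to\ell_2^n$ has an extension to $X$ of norm at most $K\|V\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first formula for $T_\rho$ shows linearity, and the second gives the rest of (1).

For (2), write $T=T_\rho$ and $E'=E\oplus E''$. Put $\rho'=\rho\otimes\rho''$, where $\rho''$ is a $C^1$ probability density on $E''$ supported in the ball of radius $r$. For $x\in E$, the first formula gives $\|T_{\rho'}x-T_\rho x\|\leq Kr\int_E|\partial_x\rho|$. So it suffices to take $r$ small.

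For (3), use (1) and (2) to choose, for each finite-dimensional $E\subset X$ and each $\varepsilon>0$, an average $T_{E,\varepsilon}$ on $E$ that is $\varepsilon$-close to the identity on $E\cap Y$. The pointwise limit of $VT_{E,\varepsilon}$, along an ultrafilter that lets $E$ grow and $\varepsilon$ tend to $0$, is the required extension.
\end{proof}

\subsection{Second reduction: a test that vanishes on a root}

This is the only place where we use the assumption on the dimension and codimension of $Y$.

\begin{proposition}\label{start}
Let $k\geq6$ be a multiple of $3$, and let $\zeta<\lambda$. There are a root $a$ of level $k$ whose thread has name at least $\zeta$, a test $v\colon X\to\R^{N_k}$, and an average $T$ whose domain contains $u_a$, such that
$$\|v\|_2\leq45K,\qquad v=0\text{ on }\Gamma_a,\qquad\tau(v,Tu_a)\geq\tfrac19.$$
\end{proposition}

\begin{proof}
Put $N=N_k$. We regard $N$-tuples in $X$ as operators $\R^N\to X$. Let $Z$ be any infinite-dimensional Banach space. By Dvoretzky's theorem in $Z^*$, for every $n$ there is an operator $Z\to\ell_2^n$ of norm at most $1$ for which every unit vector has a preimage of norm less than $3$.

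Apply this to $X/Y$. We get a test $v^\perp\colon X\to\R^N$ that vanishes on $Y$, with $\|v^\perp\|_2\leq1$, and a tuple $x$ of vectors of norm less than $3$ with $v^\perp x=\mathrm{Id}$.

Next apply it to $Y$ with $n=2N$, and extend the resulting operator to $V\colon X\to\ell_2^{2N}$ by Lemma \ref{averages}(3). Compose $V$ with the orthogonal projection onto an $N$-dimensional subspace orthogonal to all the $Vx_j$. We get a test $v^Y\colon X\to\R^N$ with $\|v^Y\|_2\leq K$ and $v^Yx=0$, and a tuple $w$ in $Y$ of vectors of norm less than $3$ with $v^Yw=\mathrm{Id}$.

By Lemma \ref{averages}, there is an average $T$ whose domain contains $w$ and $x$, such that $\tau(v^Y,Tw)\geq9/10$. Put
$$u^\pm=\tfrac16(w\pm x),\qquad v^\pm=v^Y\mp v^\perp.$$
Then $v^\pm u^\pm=0$. Since $T$ takes its values in $Y$,
$$\tau(v^\pm,Tu^\pm)=\tfrac16\big(\tau(v^Y,Tw)\pm\tau(v^Y,Tx)\big).$$
For one choice of sign, say $+$, this is larger than $1/7$.

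The vectors of $u^+$ have norm less than $1$, so we can approximate $u^+$ by a rational port $u$. As $v^Yu^+=\frac16\mathrm{Id}$, the test
$$v'=v^+-(v^+u)(v^Yu)^{-1}v^Y$$
is well defined for $u$ close to $u^+$. It satisfies $v'u=0$, and it tends to $v^+$ as $u$ tends to $u^+$. Using Lemma \ref{averages}(2), we may therefore assume that the domain of $T$ contains $u$, and that $\|v'\|_2\leq3K$ and $\tau(v',Tu)\geq1/8$.

Let $\delta>0$. Choose a finite closed set $F$ that contains the support of $u$, and such that each $Tu_j$ is within $\delta$ of the span of $F$. Let $v$ be the completion of the function equal to $v'$ on $F$ and to $0$ elsewhere. By Lemma \ref{complete}, we have $\|v\|_2\leq45K$ and $v=v'$ on $F$. So $\tau(v,Tu)\geq1/9$ if $\delta$ is small.

Among the $\lambda$ threads attached to $u$, choose one with name at least $\zeta$ whose root $a$ satisfies $\Gamma_a\cap F=\emptyset$. Since $vu=0$, Lemma \ref{complete}(1) shows that $v=0$ on $\Gamma_a$.
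\end{proof}

\subsection{Proving the general case}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ be the $\lambda$-skein, and let $R$, $Y$ and $K$ be as above. A subspace of density less than $\lambda$ has infinite codimension. So it is enough to reach a contradiction in each of the following cases.
\begin{itemize}
\item Case (i): $\dens Y<\lambda$.
\item Case (ii): the sets $Q_r$ have no common infinite homogeneous set.
\end{itemize}
The argument has three parts. We first follow a trace along one thread. We then extract from this a self-embedding of a countable part of $\mathfrak M$, and finally we show that no such embedding exists.

\medskip
\textbf{1. Following the trace along a thread}
\medskip

Take a dense subset, of cardinality $\dens Y$, of the ball of radius $K$ in $Y$. Choose representatives of its elements in $\ell_1(\Gamma)$ of norm at most $2K$. Let $\Gamma_Y$ be the smallest closed set containing their supports.

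\begin{fact}\label{support}
We have $|\Gamma_Y|\leq\dens Y$. Every $y\in Y$ with $\|y\|\leq K$ is a limit in $X$ of finitely supported vectors of $\ell_1(\Gamma_Y)$ of norm at most $2K$.
\end{fact}

Let $\Lambda$ be the set of ordinals that occur in the labels of links contained in $\Gamma_Y$. In Case (i), the order type $\zeta$ of $\Lambda$ is less than $\lambda$, and we fix a function $\pi\colon\lambda\to\lambda$ that maps $\Lambda$ increasingly onto $\zeta$. In Case (ii), put $\zeta=0$ and $\pi=0$.

Fix a multiple $k_0\geq6$ of $3$ such that $\eta:=\eta_{k_0}\leq10^{-7}K^{-2}$, and put
$$A_n=180^n\cdot45K/\eta,\qquad\sigma_n=400K\eta\,(180\eta)^n.$$
We will choose levels with $k_{n+1}\in\{3k_n+1,3k_n+2\}$. Then $\eta_{k_n}\leq\eta^{4^n}\leq\eta^{n+3}$ for $n\geq1$. Put $d_0=\eta_{k_1}$, and $d_n=180\,\eta_{k_n}A_n$ for $n\geq1$. Direct substitution, using \eqref{numbers}, gives
\begin{equation}\label{errors}
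2N_{k_n}^{-1/6}A_n\leq\sigma_n,\qquad400\,\eta_{k_{n+1}}A_n+6d_n\leq\sigma_{n+1},\qquad62K\sum_{m\geq0}\sigma_m\leq\tfrac1{100}.
\end{equation}

A \emph{position at step $n$} consists of
\begin{itemize}
\item a link $a_n$ of level $k_n$, with label $(\alpha_0,\dots,\alpha_n)$;
\item an average $T_n$ whose domain contains the port of $a_n$;
\item a test $v_n$ and a function $z_n$, both from $\Gamma$ to $\R^{N_{k_n}}$;
\item a set $\mathcal C_n$ of links of level $k_n$.
\end{itemize}
They are required to satisfy:
\begin{enumerate}[label=(\Alph*)]
\item $\tau(v_n,T_nu_{a_n})\geq\frac19-62K\sum_{m<n}\sigma_m$.
\item $\|z_n\|_2\leq A_n$ and $\|\eta_{k_n}^{-1}\Theta_{k_n}v_n-\Theta_{k_n}z_n\|_\infty\leq\sigma_n$.
\item $z_n$ vanishes on the generators of every link of level $k_n$ outside $\mathcal C_n$. If $\mathcal C_n$ is empty, then $z_n=0$.
\end{enumerate}
Informally, $\mathcal C_n$ is the set of links that may still carry the trace.

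Proposition \ref{start} provides $a_0$, $v_0$ and $T_0$, with $\alpha_0\geq\zeta$. Put $z_0=v_0/\eta$, and let $\mathcal C_0$ be the non-empty set of all links of level $k_0$ other than $a_0$. This is a position at step $0$.

\begin{claim}\label{step}
In the position at step $n$, the set $\mathcal C_n$ is non-empty. Moreover, there is a finite closed set $F_n\subset\Gamma_Y$ with the following property. Put
$$S_0=\mathcal C_0,\qquad S_n=\{b\in\mathcal C_n\colon\Gamma_b\subset F_n\}\quad(n\geq1).$$
Then for every $\alpha_{n+1}<\lambda$ there is a position at step $n+1$ in which $a_{n+1}$ is a child of $a_n$ with label $(\alpha_0,\dots,\alpha_{n+1})$, and $\mathcal C_{n+1}$ is the set of links of level $k_{n+1}$ whose parent lies in $S_n$.
\end{claim}

\begin{proof}[Proof of Claim \ref{step}]
Write $k=k_n$ and $e_\omega=e_{a_n,\omega}$, and put $f=\eta_k^{-1}\Theta_kv_n$. Let $\delta>0$ be small.

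\emph{Making the test sparse.} By Lemma \ref{averages}(2), choose an average $T_{n+1}$ whose domain contains $\Gamma_{a_n}$, and which is $\delta$-close to $T_n$ on the port of $a_n$. By Fact \ref{support}, there is a finite closed set $F_n\subset\Gamma_Y$ such that each $T_{n+1}e_\omega$ is within $\delta$ of a vector of $\ell_1(F_n)$ of norm at most $2K$. Define $\phi\colon\Gamma\to\R^{\Omega_k}$ by
$$\phi=\theta_k\circ z_n\ \text{ on }F_n,\qquad\phi=0\ \text{ elsewhere},$$
and let $g$ be its completion. By Lemmas \ref{sparse} and \ref{complete}(2),
\begin{equation}\label{sizes}
\|\phi\|_2\leq2A_n,\qquad\|\phi\|_{4/3}\leq N_kA_n,\qquad\|g\|_2\leq30A_n.
\end{equation}
By Lemma \ref{sparse}, (B) and \eqref{errors}, we have $\|\phi(\gamma)-f(\gamma)\|_\infty\leq2\sigma_n$ on $F_n$. So Lemma \ref{complete}(3) gives $\|g(\gamma)-f(\gamma)\|_\infty\leq30\sigma_n$ on $F_n$.

Put $t_\omega=g_\omega(T_{n+1}e_\omega)$. The bounds on $f$ and $g$ do not depend on $\delta$. Hence, if $\delta$ was chosen small enough, Lemma \ref{trace} yields
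\begin{equation}\label{newtrace}
\E\,t_\omega\geq\tau(v_n,T_nu_{a_n})-61K\sigma_n.
\end{equation}
The right-hand side is positive by (A) and \eqref{errors}. Therefore $g\neq0$, so $z_n\neq0$, and $\mathcal C_n\neq\emptyset$ by (C).

\emph{Choosing the child.} Let $\alpha_{n+1}<\lambda$ be given, and put
$$\ell=k_{n+1}=3k+c(\alpha_0,\dots,\alpha_{n+1}).$$
For $I\subset\Omega_k$, write $g_I$ for the restriction of $g$ to the coordinates in $I$. We look for a set $I$ with $|I|=N_\ell$ such that
\begin{gather}
\frac1{N_\ell}\sum_{\omega\in I}t_\omega\geq\E\,t_\omega-K\sigma_n,\label{block}\\
\|g_I(\gamma)\|_2\leq d_n\quad\text{whenever }\gamma\in\Gamma_b,\ k(b)=k,\ b\notin S_n.\label{quiet}
\end{gather}
If $b$ is as in \eqref{quiet}, then $\phi=0$ on $\Gamma_b$. This follows from (C) when $b\notin\mathcal C_n$, and otherwise from $\Gamma_b\cap F_n=\emptyset$. So Lemma \ref{complete}(1), \eqref{means} and \eqref{sizes} give
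\begin{equation}\label{majorant}
|g(\gamma)|\leq6\eta_kq_b(g)\ \text{ for }\gamma\in\Gamma_b,\qquad\|6\eta_kq_b(g)\|_2\leq180\,\eta_kA_n.
\end{equation}
If $n\geq1$, this proves \eqref{quiet} for every $I$. We then let $I$ index the $N_\ell$ largest of the numbers $t_\omega$.

If $n=0$, the only link to consider is $b=a_0$. Put $h=6\eta\,q_{a_0}(g)$, so that $\|h\|_2\leq8100K$. Discard the coordinates $\omega$ with $h_\omega>\eta_\ell/\sqrt{N_\ell}$. There are at most $(8100K)^2\eta_\ell^{-2}N_\ell\leq N_\ell^3$ of them, while $|\Omega_k|=N_{3k+3}\geq N_\ell^4$. Since $|t_\omega|\leq30A_0K$, discarding them lowers the average of the $t_\omega$ by at most $60A_0K/N_\ell\leq K\sigma_0$. Let $I$ index the $N_\ell$ largest of the remaining $t_\omega$. Then \eqref{block} holds, and \eqref{quiet} follows from \eqref{majorant}.

Let $a_{n+1}$ be the child of $a_n$ determined by $\alpha_{n+1}$ and $I$, and put $v_{n+1}=g_I$. Condition (A) at step $n+1$ follows from \eqref{newtrace} and \eqref{block}.

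\emph{Locating the new trace.} The test $g_I$ is the completion of $\phi_I$. By \eqref{sizes}, we may apply Proposition \ref{estimate} with $A=2A_n$ and $P=30A_n$. It gives a function $z$ with $\|z\|_2\leq180A_n=A_{n+1}$ and
$$\|\eta_\ell^{-1}\Theta_\ell v_{n+1}-\Theta_\ell z\|_\infty\leq400\,\eta_\ell A_n.$$
Let $b$ be a link of level $\ell$ outside $\mathcal C_{n+1}$. Its port consists of generators of its parent, which has level $k$ and is not in $S_n$. By \eqref{quiet} we have $P_b\leq d_n$, and so $\|z(\gamma)\|_2\leq6d_n$ on $\Gamma_b$. Define $z_{n+1}$ by changing $z$ to $0$ on all these sets $\Gamma_b$.

If $\mathcal C_{n+1}$ is empty, we instead apply the proposition with $P=d_n$, and put $z_{n+1}=0$. In either case $\|z-z_{n+1}\|_2\leq6d_n$. So (B) follows from \eqref{theta} and \eqref{errors}, and (C) holds by construction.
\end{proof}

\medskip
\textbf{2. Extracting a self-embedding}
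\medskip

Apply Claim \ref{step} for $n=0,1,2,\dots$. The ordinal $\alpha_{n+1}$ is arbitrary, and it is chosen after $F_n$. By the usual interleaving of countably many lists, we can arrange that the set $H=\{\alpha_n\colon n\geq0\}$ has these two properties:
\begin{itemize}
\item $H$ contains every ordinal that occurs in the label of a link contained in some $F_n$;
\item $H$ is closed under $\pi$ and under Skolem functions for $\mathfrak M$, so it is an elementary substructure of $\mathfrak M$.
\end{itemize}

For $n\geq1$ the set $S_n$ is finite. It is non-empty, because $\mathcal C_{n+1}$ is non-empty. Every element of $S_{n+1}$ is a child of an element of $S_n$. By K\"onig's lemma there are links $b_n\in S_n$, $n\geq1$, such that each $b_{n+1}$ is a child of $b_n$. Write $(\beta_0,\dots,\beta_n)$ for the label of $b_n$. All the $\beta_n$ belong to $H\cap\Lambda$.

The parent of $b_1$ is a root different from $a_0$, so $\beta_0\neq\alpha_0$. The links $b_n$ and $a_n$ have the same level, so
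$$c(\beta_0,\dots,\beta_n)=c(\alpha_0,\dots,\alpha_n)\qquad\text{for all }n\geq1.$$
This says that the sequences $(\alpha_n)$ and $(\beta_n)$ satisfy the same formulas in $\mathfrak M$. We have proved the following.

\begin{fact}\label{embedding}
The rule $j(\alpha_n)=\beta_n$ defines a map $j\colon H\to H\cap\Lambda$ that preserves all formulas of $\mathfrak M$, and $j(\alpha_0)\neq\alpha_0$. In particular, $j$ is strictly increasing.
\end{fact}

\medskip
\textbf{3. The contradiction}
\medskip

Recall that a strictly increasing self-map of a well-ordered set cannot move any point down.

In Case (i), the map $\pi\circ j\colon H\to H$ is strictly increasing, and $\pi(j(\alpha_0))<\zeta\leq\alpha_0$. This is impossible.

In Case (ii), let $\kappa_0$ be the least element of $H$ moved by $j$, and put $\kappa_i=j^i(\kappa_0)$. Then $\kappa_0<\kappa_1<\cdots$. Fix $r\geq1$ and indices $0\leq i_1<\dots<i_t$ with $1\leq t\leq r$. For every $(r-t)$-tuple $\bar\xi$ of elements of $H$ below $\kappa_0$, an application of $j$ gives
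\begin{equation}\label{shift}
Q_r(\bar\xi,\kappa_{i_1},\dots,\kappa_{i_t})\iff Q_r(\bar\xi,\kappa_{i_1+1},\dots,\kappa_{i_t+1}).
\end{equation}
The assertion that \eqref{shift} holds for all $\bar\xi$ below $\kappa_0$ is a first-order formula with parameters in $H$. It holds in $H$, and hence in $\mathfrak M$. Applying $j^m$ to this formula, we see that \eqref{shift} holds for all $\bar\xi$ below $\kappa_m$ whenever $m\leq i_1$.

Consequently, the truth value of $Q_r(\kappa_{n_1},\dots,\kappa_{n_r})$, for $n_1<\dots<n_r$, does not change when we add $1$ to all indices in a final segment. Every increasing $r$-tuple of indices is obtained from $(0,\dots,r-1)$ by such moves. So $\{\kappa_i\colon i\geq0\}$ is homogeneous for every $Q_r$, contrary to the assumption of Case (ii).
\end{proof}

\begin{remark}
The proof has two limitations. The restriction on $\lambda$ in part (ii) is used only in the last step, and we do not know whether Lipschitz indecomposable spaces exist at or above an $\omega$-Erd\H{o}s cardinal. Also, Lemma \ref{averages}(2) is applied infinitely often, at smaller and smaller scales, so the argument does not cover retractions that are merely uniformly continuous.
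\end{remark}

\end{document}
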